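\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\let\eps\varepsilon
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\Ex{\mathbb{E}}
\def\D{\mathcal{D}}
\def\E{\mathcal{E}}
\def\K{\mathcal{K}}
\def\0{\mathbf{0}}
\def\<{\langle}
\def\>{\rangle}
\newcommand{\tr}{\operatorname{tr}}

\title{The rate of fixation for zero-temperature Glauber dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the zero-temperature Glauber dynamics of the Ising model on $\Z^d$, started from a sparse random set of minus spins. We prove that for every $d \ge 3$ the probability that a given spin is minus after time $t$ is $\exp(-t^{1+o(1)})$. This determines the exponent left open by Fontes, Schonmann and Sidoravicius in 2002, and shows that it has the value predicted by the droplet theory of Huse and Fisher. The proof combines a one-step hierarchy argument, resembling those in bootstrap percolation, with a bound on the lifetime of a droplet of arbitrary shape in terms of its surface area.
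\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

According to the droplet theory of Huse and Fisher~\cite{HF}, the ordered phase of the Ising model relaxes like $\exp(-c\sqrt{t})$ in two dimensions, and exponentially fast in three or more. For the zero-temperature dynamics, started from a sparse random set of minus spins, Fontes, Schonmann and Sidoravicius~\cite{FSS} proved that the exponent of $t$ in two dimensions is indeed $1/2$. In higher dimensions they obtained only the lower bound $1/d$. We shall show that the exponent is $1$ for every $d \ge 3$.

The model is defined as follows. We allow ties to be broken unevenly, but the case of main interest is $\alpha = 1/2$.

\begin{definition}\label{def:model}
Let $d \ge 2$ and $1/2 \le \alpha \le 1$. Each site of $\Z^d$ has a spin, plus or minus, and an independent Poisson clock of rate $1$. Each ring comes with an independent coin, which shows plus with probability $\alpha$. When its clock rings, a site adopts the spin of the majority of its $2d$ neighbours, or that of the coin if there is a tie. We write $\xi^B_t$ for the set of minus sites at time $t$, when this set is initially $B$.
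\end{definition}

Let $A$ contain each site of $\Z^d$ independently with probability $p$, and set
$$\theta(t) := \P\big( \0 \in \xi^A_s \text{ for some } s \ge t \big).$$
The clock at the origin may fail to ring, so $\theta(t) \ge p e^{-t}$. The droplet heuristic gives a competing estimate. A droplet of diameter $L$ should appear with probability about $\exp(-L^{d-1})$ and live for time about $L^2$, so it contributes $\exp(-t^{(d-1)/2})$. This is slower than exponential only when $d = 2$.

It was shown in~\cite{FSS} that if $p$ is small, then $\theta(t) \le \exp(-t^{1/d - o(1)})$, and that this is sharp when $d = 2$. Morris~\cite{Morris} proved that the range of $p$ for which the system fixates approaches $(0,1/2)$ as $d \to \infty$. Later progress on the rate came from the study of a single cube of side $L$, which dies in time $L^2 (\log L)^{O(1)}$ with high probability. This was proved by Caputo, Martinelli, Simenhaus and Toninelli~\cite{CMST} for $d = 3$, and by Lacoin~\cite{Lac} for $d \ge 4$. Inserted into the argument of~\cite{FSS}, as was done by Damron, Petrov and Sivakoff~\cite{DPS}, their bounds give the exponent $1/3$ for all $d \ge 3$. To our knowledge nothing better was known for $\alpha = 1/2$.

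Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d \ge 3$ and $\alpha = 1/2$. There exists $p_0 = p_0(d) > 0$ such that if\/ $0 < p < p_0$ and $\eps > 0$, then
$$p e^{-t} \le \theta(t) \le \exp\big( - t^{1-\eps} \big)$$
for all sufficiently large $t$.
\end{theorem}

We do not prove that the $\eps$ can be removed. It is, however, lost only in our estimate for a single droplet. The reduction to a single droplet loses just a constant factor in the exponent, and therefore has two further consequences.

\begin{theorem}\label{thm:sharp}
For each $d \ge 2$ there exists $p_0 = p_0(d) > 0$ such that the following hold for all $p < p_0$, some $c = c(d,\alpha) > 0$, and all sufficiently large $t$.
\begin{itemize}
\item[$(a)$] If $d = 2$ and $\alpha = 1/2$, then $\theta(t) \le e^{-c\sqrt{t}}$.
\item[$(b)$] If $\alpha > 1/2$, then $\theta(t) \le e^{-ct}$.
\end{itemize}
\end{theorem}

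Part~$(a)$ removes the $o(1)$ from the upper bound of~\cite{FSS}. The dynamics in~$(b)$ were studied in~\cite{DPS}, for arbitrary $p < 1$ and $\alpha$ sufficiently close to $1$. The bounds obtained there are $\exp(-ct/\log^2 t)$ for $d = 2$, and stretched exponentials with exponents $1/2 - o(1)$ for $d = 3$ and $1/3 - o(1)$ for $d \ge 4$.

\subsection{The lifetime of a droplet}

Given a finite set $Q \subset \Z^d$, let $\partial Q$ be the set of edges with exactly one endpoint in $Q$. Run the dynamics with all of $Q$ initially minus, and with every other site frozen at plus. The \emph{lifetime} $\tau(Q)$ is the time at which the last minus spin disappears.

\begin{theorem}\label{thm:life}
Let $d \ge 3$, $\alpha = 1/2$ and $0 < \eps < 1$. There exists $C > 0$ such that if $n$ is sufficiently large and $Q \subset \Z^d$ is a finite set with $|\partial Q| \le n$, then
$$\P\big( \tau(Q) > t \big) \le \exp\big( C n \log n - n^{-\eps} t \big)$$
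for every $t \ge 0$.
\end{theorem}

For a cube of side $L$ in $\Z^3$ this gives lifetime $L^{2+o(1)}$, which is slightly less precise than~\cite{CMST}. What is new is that the bound fails with probability only $\exp(-L^2)$, and that no assumption is made about the shape of $Q$. Both features are needed for Theorem~\ref{thm:main}.

\section{An outline of the proof}\label{sec:outline}

Throughout, $C$ and $c$ denote positive constants whose values may change from line to line. All processes are driven by the same clocks and coins. Under this coupling the set of minus sites is increasing in the initial set and in the boundary condition.

\subsection{Sub-additivity and one-step hierarchies}

The first half of the proof resembles the method by which Balister, Bollob\'as, Morris and Smith~\cite{BBMS} bound the growth of general monotone cellular automata, and which goes back to Aizenman and Lebowitz~\cite{AL}. It shares two ideas with~\cite{BBMS}. One is to replace the diameter of a droplet by a measure of size that is sub-additive when droplets merge and are closed up. The other, which we take from~\cite{BBMS} for the proof of Lemma~\ref{lem:onestep}, is to unfold the hierarchy by which a droplet forms only one step at a time, and to pay for the choices at that step by letting the exponential rate in the induction hypothesis deteriorate slowly with the scale.

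For us the size is the surface area. Since small droplets die, the total deterioration over all scales is finite, and we obtain the following reduction in Section~\ref{sec:hier}.

\begin{prop}\label{prop:reduce}
For each $d \ge 2$ there exist $p_0, C > 0$ such that if $p < p_0$ and $\alpha \ge 1/2$, then for every integer $n \ge 1$ and every $t \ge 0$,
$$\theta(t) \le e^{-n} + e^{Cn} \max_{|\partial Q| \le 2dn} \P\big( \tau(Q) > t \big).$$
\end{prop}

The removal of isolated clusters one scale at a time is familiar from the work of G\'acs~\cite{Gacs}, and our count of clusters is related to the entropy bound of Fr\"ohlich and Spencer~\cite{FS}. A cruder reduction, based on~\cite{FSS}, would serve for Theorem~\ref{thm:main} but not for Theorem~\ref{thm:sharp}.

\subsection{A discrete Willmore inequality}

The second half of the proof needs different tools. We cut the droplet into three-dimensional slices, and cover each slice by a moving monotone surface.

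Order $\Z^3$ coordinatewise. A set $D \subset \Z^3$ is a \emph{down-set} if $y \le x \in D$ implies $y \in D$, and $X^\downarrow$ denotes the smallest down-set containing $X$. For $G \subset \Z^3$, let $\D(G)$ be the graph whose vertices are the down-sets contained in $G$, two of them being adjacent if they differ in one site. Set
$$\E_G(f) := \sum_{\{D,D'\} \in E(\D(G))} \big( f(D) - f(D') \big)^2,$$
and write $[n] := \{1,\dots,n\}$.

\begin{prop}\label{prop:willmore}
Let $0 < \eps < 1$, and let $n$ be sufficiently large in terms of $\eps$. Let $G \subset \Z^3$, and let $f \colon \D(G) \to \R$ be supported on sets of the form $X^\downarrow$ with $\emptyset \ne X \subset [n]^3$. Then
$$\sum_D f(D)^2 \le n^{\eps} \, \E_G(f).$$
\end{prop}

This is a lattice analogue of Willmore's inequality~\cite{Will}, which states that the integral of the squared mean curvature of a closed surface in $\R^3$ is bounded below by an absolute constant. As in the classical proof, we touch the surface from above with planes of all slopes. If the surface stays near such a plane only along a ridge of width $\ell$, then it is far from local equilibrium, and relaxes in time roughly $\ell^2$. On the other hand, the slopes that produce width $\ell$ near a given site form a set of area roughly $\ell^{-2}$. These two factors cancel.

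We study ridges in Section~\ref{sec:ridges}, and prove Proposition~\ref{prop:willmore} in Section~\ref{sec:willmore}. The three theorems are deduced in Section~\ref{sec:proof}.

\section{The size of a droplet}\label{sec:size}

In this section and the next, distances are in the $\ell^\infty$ norm. The \emph{closure} $[B]$ of a set $B \subset \Z^d$ is obtained by repeatedly adding sites with at least $d$ neighbours in the set. A site needs $d$ minus neighbours to become minus, so $\xi^B_t \subset [B]$ for all $t$. The following facts are standard.

\begin{lemma}\label{lem:size}
Let $B, B' \subset \Z^d$ be finite.
\begin{itemize}
\item[$(a)$] $|\partial [B \cup B']| \le |\partial B| + |\partial B'|$. In particular, $|\partial [B]| \le 2d|B|$.
\item[$(b)$] A finite connected set $Q$ lies in a cube with $|\partial Q|/2$ sites on each side.
\item[$(c)$] Every site of $[B]$ is within distance $d|B|$ of $B$.
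\end{itemize}
\end{lemma}

\begin{proof}
Adding a site with at least $d$ neighbours in a set does not increase the number of boundary edges, which gives~$(a)$. Each hyperplane $\{x_i = k\}$ that meets $Q$ contains at least two edges of $\partial Q$, which gives~$(b)$. Part~$(c)$ follows, since every component of $[B]$ meets $B$.
\end{proof}

Next we bound the lifetime by studying the dynamics on a face of the droplet, assisted by minus half-spaces behind it. For cubes this argument appears in~\cite{FSS}. The \emph{$k$-slices} of $Q \subset \Z^d$ are the connected components of the sets $Q_y := \{ x \in \Z^k : (x,y) \in Q \}$, for $y \in \Z^{d-k}$. Their boundaries and lifetimes are taken in $\Z^k$.

\begin{lemma}\label{lem:slice}
Let $2 \le k \le d$, and let $Q_1, \dots, Q_r$ be the $k$-slices of a finite set $Q \subset \Z^d$. Then $\sum_i |\partial Q_i| \le |\partial Q|$, and for every $\lambda \ge 0$,
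$$\Ex\big[ e^{\lambda \tau(Q)} \big] \le \prod_{i=1}^r \Ex\big[ e^{\lambda \tau(Q_i)} \big].$$
\end{lemma}

\begin{proof}
The sets $\partial Q_i$ are disjoint subsets of $\partial Q$. Order $\Z^{d-k}$ lexicographically, and set $H_y := \Z^k \times \{ y' : y' > y \}$. Each site of $H_y$ has at least $d + k$ neighbours in $H_y$, so once $H_y$ is entirely plus it remains so.

From that time on, each site of $\Z^k \times \{y\}$ has $d - k$ plus neighbours in $H_y$. If its other $d - k$ neighbours outside this layer were frozen at minus, then it would follow the $k$-dimensional rule. By monotonicity and the strong Markov property, the further time needed to clear the layer is therefore dominated, conditionally on the past, by $\tau(Q_y)$. Finally, $\tau(Q_y)$ is at most the sum of the independent lifetimes of the components of $Q_y$.
\end{proof}

We shall use two known estimates for the lifetime $\tau_L$ of the square $[L]^2$. There is a constant $C = C(\alpha)$ such that, for all $L \ge 1$,
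\begin{equation}\label{eq:squares}
\begin{aligned}
\P\big( \tau_L > CL^2 \big) & \le e^{-L/C} \qquad \text{if } \alpha = 1/2,\\
\P\big( \tau_L > CL \big) & \le e^{-L/C} \qquad \text{if } \alpha > 1/2.
\end{aligned}
\end{equation}
These are~\cite[Theorem~1.3]{FSS} and~\cite[Theorem~3.2]{DPS} respectively. By monotonicity, the first also holds for all $\alpha > 1/2$ with the same constant.

\begin{lemma}\label{lem:planar}
Let $d \ge 2$, and let $Q \subset \Z^d$ be a finite set with $|\partial Q| \le n$.
\begin{itemize}
\item[$(a)$] $\P( \tau(Q) > t ) \le \exp( Cn - ct/n )$, with constants independent of $\alpha \ge 1/2$.
\item[$(b)$] If $\alpha > 1/2$, then $\P( \tau(Q) > t ) \le \exp( Cn - ct )$, with constants depending on $\alpha$.
\end{itemize}
\end{lemma}

\begin{proof}
By monotonicity and the Markov property,~\eqref{eq:squares} gives $\P( \tau_L > jCL^2 ) \le e^{-jL/C}$ for every integer $j \ge 0$. Hence $\Ex[ e^{c\tau_L/L} ] \le e^{CL}$. By Lemma~\ref{lem:size}$(b)$, each $2$-slice $Q_i$ lies in a square of side $|\partial Q_i| \le n$, so $\Ex[ e^{c\tau(Q_i)/n} ] \le e^{C|\partial Q_i|}$. Now~$(a)$ follows from Lemma~\ref{lem:slice} and Markov's inequality. Part~$(b)$ follows in the same way from $\Ex[ e^{c\tau_L} ] \le e^{CL}$.
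\end{proof}

\section{One-step hierarchies}\label{sec:hier}

In this section we prove Proposition~\ref{prop:reduce}. Let $j_0 = j_0(d)$ be a sufficiently large integer, and for each $j \ge j_0$ set
$$m_j := 2^j \qquad \text{and} \qquad R_j := m_j^5.$$
A set is \emph{$j$-connected} if it is connected when sites at distance at most $R_j$ are joined. We define \emph{$j$-components} accordingly, and call a set \emph{$j$-small} if it has at most $m_j$ sites.

A \emph{chain} of length $k$, completed by time $t$, is a nearest-neighbour walk $x_0, \dots, x_k$ together with rings of $x_1, \dots, x_k$ at times $t_1 < \dots < t_k \le t$. The expected number of these ending at a given site is at most $(2dt)^k/k!$. If $x \in \xi^B_t$, then some chain from $B$ to $x$ is completed by time $t$.

\begin{definition}\label{def:faulty}
A $j$-small set $B$ is \emph{$j$-faulty} if $\xi^B$ is non-empty at time $m_j^4$, or if a chain of length $R_j/4$ ending within distance $2$ of $[B]$ is completed by time $m_j^4$.
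\end{definition}

By Lemma~\ref{lem:size}$(c)$, this event depends only on the clocks and coins at distance less than $R_j/2$ from $B$. By Lemmas~\ref{lem:size} and~\ref{lem:planar}$(a)$, its probability is at most
\begin{equation}\label{eq:faulty}
\exp\big( Cm_j - c m_j^3 \big) + m_j (2dm_j + 5)^d \, \frac{(2d m_j^4)^{R_j/4}}{(R_j/4)!} \le \exp\big( -m_j^2 \big).
\end{equation}

\begin{definition}\label{def:spanned}
A finite $j$-connected set $B$ is \emph{$j$-spanned} if $B \subset A$ and, for each $j_0 \le i < j$, every $i$-small $i$-component of $B$ is $i$-faulty.
\end{definition}

Let $s_i(B)$ be the number of $i$-small $i$-components of $B$, and define
$$w_j(B) := \exp\bigg( - \sum_{i = j_0}^{j-1} m_i s_i(B) \bigg) \qquad \text{and} \qquad Z_j(q) := \sum_{B} q^{|B|} w_j(B),$$
where the second sum is over finite $j$-connected sets containing $\0$.

\begin{lemma}\label{lem:spanned}
A finite $j$-connected set $B$ is $j$-spanned with probability at most $p^{|B|} w_j(B)$.
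\end{lemma}

\begin{proof}
Let $E_i$ be the event that every $i$-small $i$-component of $B$ is $i$-faulty. Distinct $i$-components are more than $R_i$ apart, so $\P(E_i) \le \exp( -m_i^2 s_i(B) )$, by~\eqref{eq:faulty} and independence. Since $\sum_i 1/m_i \le 1$, we have $\P( \bigcap_i E_i ) \le \prod_i \P(E_i)^{1/m_i} \le w_j(B)$. The events $E_i$ are independent of $A$, so the lemma follows.
\end{proof}

The next lemma is the main step. The rate $q_j$ is allowed to fall a little at each scale, and the slack pays for one step of the hierarchy.

\begin{lemma}\label{lem:onestep}
There exists $q = q(d) > 0$ such that $\sum_{j \ge j_0} Z_j(q) < \infty$.
\end{lemma}

\begin{proof}
The number of $j_0$-connected sets of size $k$ containing $\0$ is at most exponential in $k$, so we may choose $q_{j_0} > 0$ with $Z_{j_0}(q_{j_0}) \le 1$. Set
$$\delta_j := m_j^{-1/2}, \qquad \gamma_j := \exp\big( -\sqrt{m_j} \big) \qquad \text{and} \qquad q_{j+1} := e^{-2\delta_j} q_j.$$
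We shall show that if $Z_j(q_j) \le 1$, then $Z_{j+1}(q_{j+1}) \le \gamma_j$. The lemma then follows by induction, with $q := \lim_j q_j > 0$.

For a finite $j$-connected set $B'$, set $\varphi(B') := q_{j+1}^{|B'|} w_{j+1}(B')$. If $B'$ is $j$-small then $w_{j+1}(B') = e^{-m_j} w_j(B')$, and otherwise $e^{-\delta_j |B'|} \le \gamma_j$. In both cases
$$\varphi(B') e^{\delta_j |B'|} \le \gamma_j \, q_j^{|B'|} w_j(B'),$$
and so, by the induction hypothesis,
\begin{equation}\label{eq:slack}
\sum_{B' \ni \0} \varphi(B') e^{\delta_j |B'|} \le \gamma_j.
\end{equation}

The term of $Z_{j+1}(q_{j+1})$ corresponding to a set $B$ is the product of $\varphi(B')$ over the $j$-components $B'$ of $B$. Let $Y_k$ be the sum of the terms with at most $k$ such components, so $Y_0 = 0$. Given a set $B$ counted by $Y_{k+1}$, remove the $j$-component $B'$ containing $\0$. Each $(j+1)$-component of the remainder has at most $k$ $j$-components, and contains a site within distance $R_{j+1}$ of $B'$. Summing over these sites and over the sets containing them, we obtain
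$$Y_{k+1} \le \sum_{B' \ni \0} \varphi(B') \, (1 + Y_k)^{|B'| (2R_{j+1} + 1)^d}.$$
Since $j_0$ is large, $(2R_{j+1} + 1)^d \gamma_j \le \delta_j$. Thus $Y_k \le \gamma_j$ implies $Y_{k+1} \le \gamma_j$, by~\eqref{eq:slack}. Letting $k \to \infty$ completes the proof.
\end{proof}

It remains to connect spanned sets with the dynamics. Set $A_{j_0} := A$, and obtain $A_{j+1}$ from $A_j$ by deleting every $j$-component that is $j$-small and not $j$-faulty. We call the deleted sets \emph{clusters} of level $j$.

\begin{lemma}\label{lem:decompose}
If $p < q$, then almost surely every cluster of level $j$ is $j$-spanned, and $\xi^A_t = \bigcup_B \xi^B_t$ for every $t \ge 0$, where the union is over the clusters of all levels.
\end{lemma}

\begin{proof}
For $i < j$, the set $A_j$ is a union of $i$-components of $A_i$ that were not deleted. Hence every finite $j$-component of $A_j$ is $j$-spanned.

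Suppose that $j$ is minimal such that $A_j$ has an infinite $j$-component. Then some site lies in arbitrarily large $j$-spanned sets: take finite $j$-connected unions of $(j-1)$-components, or of single sites if $j = j_0$. By Lemmas~\ref{lem:spanned} and~\ref{lem:onestep}, this has probability zero. It follows that $\P( x \in A_j ) \le Z_j(p) \to 0$, so almost surely every site of $A$ is eventually deleted.

We claim that
\begin{equation}\label{eq:peel}
\xi^{A_j}_t = \xi^{A_{j+1}}_t \cup \bigcup_B \xi^B_t,
\end{equation}
where $B$ runs over the clusters of level $j$. The closures of these clusters are more than $R_j - 2dm_j > 2$ apart. Since $B$ is not $j$-faulty, the process $\xi^{A_{j+1}}$ stays at distance greater than $2$ from $[B]$ until time $m_j^4$, and from then on $\xi^B$ is empty. So at every moment a site and its neighbours meet at most one of the sets on the right of~\eqref{eq:peel}. Their union therefore obeys the update rule, which proves~\eqref{eq:peel}.

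Finally, only finitely many sites start a chain that ends at a given site $x$ and is completed by time $t$. Thus $x \notin \xi^{A_j}_t$ for all large $j$, and the lemma follows by iterating~\eqref{eq:peel}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reduce}]
Suppose that $\0 \in \xi^A_s$ for some $s \ge t$. By Lemma~\ref{lem:decompose}, there is a cluster $B$ with $\0 \in \xi^B_s \subset [B]$. This cluster has a site within distance $d|B|$ of $\0$, by Lemma~\ref{lem:size}$(c)$. The probability that there is such a cluster with $|B| > n$ is therefore at most
$$\sum_{k > n} (2dk+1)^d \, (p/q)^k \sum_{j \ge j_0} Z_j(q) \le e^{-n},$$
provided that $p_0$ is sufficiently small.

If $|B| \le n$, let $Q$ be the component of $[B]$ containing $\0$, together with the finite components of its complement. Then $|\partial Q| \le 2dn$ by Lemma~\ref{lem:size}$(a)$, and $\tau(Q) > t$ by monotonicity. Both $Q$ and its complement are connected, so by the Peierls argument (see, e.g.,~\cite{Timar}) there are at most $e^{Cn}$ choices for $Q$. The union bound completes the proof.
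\end{proof}

\section{Ridges}\label{sec:ridges}

In this section we show that a random monotone surface is very unlikely to contain a long narrow ridge. From now on, distances in the plane are Euclidean. We identify a down-set $D$ with its height function $h_D(y) := \sup\{ k : (y,k) \in D \}$, for $y \in \Z^2$. This function is weakly decreasing in both coordinates, and may take the value $-\infty$.

\subsection{Monotone surfaces}

The \emph{rim} $\Lambda'$ of a finite set $\Lambda \subset \Z^2$ is the set of sites outside $\Lambda$ with a neighbour in $\Lambda$. A \emph{family of surfaces} over $\Lambda$ is a non-empty finite set consisting of all decreasing functions $h$ that take prescribed values outside $\Lambda$ and satisfy $h(y) \in I_y$ for each $y \in \Lambda$. Here each $I_y$ is a prescribed interval of integers, or $\{-\infty\}$.

The \emph{heat-bath chain} on a family chooses $y \in \Lambda$ uniformly, and resamples $h(y)$ uniformly from
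\begin{equation}\label{eq:heatbath}
I_y \cap \Big[ \max\big\{ h(y+e_1), h(y+e_2) \big\}, \; \min\big\{ h(y-e_1), h(y-e_2) \big\} \Big].
\end{equation}
The chain is reversible with respect to the uniform measure. It is irreducible, since one can pass from $h$ down to $\min\{h,h'\}$ and then up to $h'$ in unit steps.

Both endpoints of~\eqref{eq:heatbath} are increasing in $h$ and in the endpoints of $I_y$. Coupling two chains therefore gives the usual comparison principle: \emph{raising the values on the rim, or the endpoints of the intervals $I_y$, stochastically raises a uniform member of the family on $\Lambda$.}

The next lemma uses the contraction argument of Wilson~\cite{Wilson}. A version for mixing times was proved by Caputo, Martinelli and Toninelli~\cite{CMT}. For a function $f$ on a family $\K$, let $\bar f$ be its mean, and let $\E_\K(f)$ be the sum of $(f(h) - f(h'))^2$ over the pairs in $\K$ that differ by $1$ at a single site.

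\begin{lemma}\label{lem:poincare}
Let $\K$ be a family of surfaces over a set of diameter at most $L$, with $|I_y| \le M + 1$ for every $y$, where $L, M \ge 1$. Then for every $f \colon \K \to \R$,
$$\sum_{h \in \K} \big( f(h) - \bar f \, \big)^2 \le C M^2 L^2 \, \E_\K(f).$$
\end{lemma}

\begin{proof}
Choose integers $i_0$ and $r = O(L)$ such that $i(y) := y_1 - y_2 - i_0$ satisfies $0 < i(y) < r$ on $\Lambda$. Set $\phi(i) := \sin(\pi i / r)$, and give $\K$ the metric $\sum_{y \in \Lambda} \phi(i(y)) |h(y) - h'(y)|$, in which frozen sites contribute zero. This is a path metric for unit steps.

Suppose that $h'$ is obtained from $h$ by adding $1$ at $y$, and set $i := i(y)$. Couple the updates monotonically. An update at $y$ removes the discrepancy. The neighbours of $y$ with index $i+1$ are $y + e_1$ and $y - e_2$. The interval~\eqref{eq:heatbath} at $y + e_1$ can differ for $h$ and $h'$ only if $h(y) < h(y + e_1 - e_2)$, and the interval at $y - e_2$ can differ only if $h(y) \ge h(y + e_1 - e_2)$. So at most one of these two intervals changes, and its mean rises by $1/2$. The same holds for the neighbours with index $i - 1$.

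The expected change in the distance is therefore at most
$$\frac{1}{|\Lambda|} \bigg( \frac{\phi(i+1) + \phi(i-1)}{2} - \phi(i) \bigg) = - \frac{1 - \cos(\pi/r)}{|\Lambda|} \, \phi(i).$$
By path coupling~\cite[Theorems~13.1 and~14.6]{LP}, the spectral gap is at least $c / (L^2 |\Lambda|)$. Equivalently,
$$\sum_h \big( f(h) - \bar f \, \big)^2 \le C L^2 \sum_{y \in \Lambda} \sum_h \big( f(h) - f_y(h) \big)^2,$$
where $f_y(h)$ is the mean of $f$ after resampling at $y$. To finish, apply the Poincar\'e inequality for a path with at most $M + 1$ vertices to each interval~\eqref{eq:heatbath}.
\end{proof}

\subsection{Saddles}

To rule out a ridge we compare it with a random surface that curves upwards along the ridge. Following Laslier and Toninelli~\cite{LT}, we find such surfaces inside boxed plane partitions, that is, lozenge tilings of hexagons.

For $b \in (0,\infty)^3$, let $g_{b,N}$ be a uniformly random decreasing function from $[\lfloor Nb_1 \rfloor] \times [\lfloor Nb_2 \rfloor]$ to $\{0, \dots, \lfloor Nb_3 \rfloor\}$. Its graph, rescaled by $N$, converges to an explicit surface~\cite{CLP}. The curved part of this surface is the graph of a function $\psi_b \colon O_b \to (0,b_3)$, where $O_b \subset (0,b_1) \times (0,b_2)$ is open. This function is smooth, jointly in $b$ and the point, and satisfies
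$$\tr\big( \Sigma(\nabla \psi_b) \, \nabla^2 \psi_b \big) = 0.$$
Here $\Sigma(u)$, for $u \in (-\infty,0)^2$, is a positive definite matrix that does not depend on $b$. We need two results from~\cite{LT}, the second of which rests on work of Petrov~\cite{Petrov}.

\begin{theorem}[\cite{LT,Petrov}]\label{thm:hex}\leavevmode
\begin{itemize}
\item[$(a)$] Let $u \in (-\infty,0)^2$, and let $H \ne 0$ be a symmetric matrix with $\tr( \Sigma(u) H ) = 0$. Then there exist $b$ and $v \in O_b$ such that $\nabla \psi_b(v) = u$ and $\nabla^2 \psi_b(v) = H$.
\item[$(b)$] Let $b$ have integer coordinates, let $K \subset O_b$ be compact, and let $\delta, k > 0$. If $N$ is a sufficiently large integer, then with probability at least $1 - N^{-k}$,
$$\big| g_{b,N}(y) - N \psi_b(y/N) \big| \le N^\delta \qquad \text{for all } y \in NK \cap \Z^2.$$
\end{itemize}
\end{theorem}

In~\cite{LT} the surface is parametrized by its projection along $(1,1,1)$. Both assertions concern the surface in $\R^3$, and on a compact subset of its curved part the change of parametrization is smooth and alters errors by a bounded factor.

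\begin{lemma}\label{lem:saddle}
There exist a closed disc $U \subset (-\infty,0)^2$, a constant $c_0 > 0$, and finitely many pairs $(b,K)$ as in Theorem~\ref{thm:hex}$(b)$, with the following property. For each $u \in U$ and each unit vector $\nu \in \R^2$, one of these pairs has a point $v \in K$ such that
$$\nabla \psi_b(v) = u \qquad \text{and} \qquad \big\< \nu, \nabla^2 \psi_b(v) \, \nu \big\> \ge c_0.$$
\end{lemma}

\begin{proof}
Set $u_0 := (-1,-1)$. Given $\nu$, let $H$ have eigenvalue $1$ on $\nu$ and eigenvalue $-\kappa$ on the perpendicular unit vector $\nu^\perp$, where $\kappa > 0$ is chosen so that $\tr( \Sigma(u_0) H ) = 0$. Let $b$ and $v$ be given by Theorem~\ref{thm:hex}$(a)$.

Since $H$ is invertible, the implicit function theorem lets us perturb $b$ to a rational vector while keeping a point with gradient $u_0$ at which the Hessian is invertible and positive on $\nu$. After scaling, $b$ has integer coordinates. By the inverse function theorem, the conclusion now holds, with a single pair $(b,K)$, for all slopes near $u_0$ and all directions near $\nu$. The lemma follows by compactness of the unit circle.
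\end{proof}

\subsection{Windows}

Fix $0 < \eps < 1$, let $n$ be large, and set $M := \lceil n^{\eps/20} \rceil$. Fix also a set $\mathcal{V}$ of $O(M)$ unit vectors such that every unit vector is within $1/M$ of one of them.

\begin{definition}\label{def:window}
Let $u \in U$. A \emph{window} of slope $u$ is a quadruple $W = (a, \ell, o, \nu)$, where $a \in \Z$, the \emph{scale} $\ell$ is a power of two with $M^3 \le \ell \le n^2$, $o \in \ell \Z^2$ and $\nu \in \mathcal{V}$. Its \emph{roof} is the function $\rho(y) := a + \< u, y \>$, and its \emph{base} and \emph{body} are
\begin{align*}
\Lambda & := \big\{ y \in \Z^2 : |\< y - o, \nu \>| \le M\ell \text{ and } |\< y - o, \nu^\perp \>| \le 5\ell \big\},\\
V & := \big\{ (y,k) \in \Lambda \times \Z : \rho(y) - M < k \le \rho(y) \big\}.
\end{align*}
A site $y$ of the rim $\Lambda'$ is an \emph{end site} if $|\< y - o, \nu \>| > M\ell$, and a \emph{side site} otherwise.

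A down-set $D$ \emph{fits} $W$ if $h_D \le \rho$ on $\Z^2$ and $h_D \le \rho - M$ at all side sites. It \emph{touches} $W$ if $h_D(y) > \rho(y) - 1$ for some $y$ with $|y - o| \le \ell$.
\end{definition}

Given $G \subset \Z^3$, the \emph{$W$-class} of $D \in \D(G)$ is the set of $D' \in \D(G)$ with $D' \setminus V = D \setminus V$. Suppose that $D$ fits $W$. Then so does every member of its class, and the class is a family of surfaces over $\Lambda$. Indeed, $I_y$ is the set of heights for which the column over $y$ lies in $G$ and agrees with $D$ outside $V$, and so
\begin{equation}\label{eq:intervals}
\min I_y \le \rho(y) - M, \qquad \max I_y \le \rho(y) \qquad \text{and} \qquad |I_y| \le M + 1.
\end{equation}

\begin{lemma}\label{lem:ridge}
If $n$ is sufficiently large in terms of $\eps$, and $D \in \D(G)$ fits a window $W$, then the proportion of its $W$-class that touches $W$ is at most $n^{-10}$.
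\end{lemma}

\begin{proof}
Let $b$ and $v$ be given by Lemma~\ref{lem:saddle} for $u$ and $\nu$, and set $N := \ell^2$. Translate $\R^3$ by an integer vector that takes $(Nv, N\psi_b(v))$ to within $O(1)$ of $(o, \rho(o) - M/2)$. Let $g$ and $\Psi$ be the resulting translates of $g_{b,N}$ and $N\psi_b(\cdot/N)$.

The base has diameter $O(M\ell) = o(N)$. Thus $\Lambda \cup \Lambda'$ corresponds to a small neighbourhood of $v$, and over this set the roof is at distance $\Omega(N)$ from the top and bottom of the box. By Taylor's theorem, for $y \in \Lambda \cup \Lambda'$ we have
$$\Psi(y) = \rho(y) - \frac{M}{2} + \frac{\big\< y - o, \nabla^2 \psi_b(v) (y - o) \big\>}{2\ell^2} + O(1),$$
since the cubic error is $O( (M\ell)^3 / N^2 ) = O(M^3/\ell) = O(1)$. The quadratic term is $O(1)$ if $|y - o| \le \ell$. Moreover, since $|\< y - o, \nu^\perp \>| \le 6\ell$, it is always at least
$$\frac{c_0 \< y - o, \nu \>^2}{4\ell^2} - O(1),$$
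which exceeds $M$ at every end site.

Since $M^6 \le N \le n^4$, Theorem~\ref{thm:hex}$(b)$, applied with $\delta = \eps/100$ and $k$ large, shows that $|g - \Psi| \le M/8$ on $\Lambda \cup \Lambda'$ with probability at least $1 - n^{-11}$. In that case both of the following events occur:
\begin{itemize}
\item[$E_1$:] $g \ge \rho - M$ on $\Lambda \cup \Lambda'$, and $g \ge \rho$ at all end sites;
\item[$E_2$:] $g(y) \le \rho(y) - 1$ whenever $|y - o| \le \ell$.
\end{itemize}
Condition on $E_1$ and on the values of $g$ outside $\Lambda$. Then $g$ is uniform on a family of surfaces over $\Lambda$ whose intervals run from $\lceil \rho(y) - M \rceil$ to the top of the box. Its values on the rim are at least those of $h_D$, because $D$ fits $W$. By~\eqref{eq:intervals} and the comparison principle, $g$ stochastically dominates a uniform member of the class of $D$ on $\Lambda$. Touching $W$ is an increasing event, so the required proportion is at most $\P( E_2^c \mid E_1 ) \le 2n^{-11}$.
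\end{proof}

\section{A discrete Willmore inequality}\label{sec:willmore}

We can now prove Proposition~\ref{prop:willmore}. We shall assign a window to each surface and slope, apply Lemmas~\ref{lem:poincare} and~\ref{lem:ridge} in that window, and integrate over the slopes.

\begin{proof}[Proof of Proposition~\ref{prop:willmore}]
Let $u \in U$, and let $D$ be in the support of $f$. Both coordinates of $u$ are negative, so $h_D(y) - \< u, y \>$ attains its maximum at some $z \in [n]^2$. Let $a$ be this maximum, rounded up, set $\rho(y) := a + \< u, y \>$, and define
$$S := \big\{ y \in \Z^2 : h_D(y) > \rho(y) - M \big\}.$$
Then $1 \le a = O(n)$. Each $y \in S$ satisfies $y_1, y_2 \le n$ and $\< u, y \> \le n + M$, so $S$ has diameter $O(n)$.

Let $\ell \ge M^3$ be the least power of two such that
\begin{equation}\label{eq:thin}
\big\{ y \in S : |y - z| \le 2M\ell \big\} \quad \text{lies in a strip of width } \ell.
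\end{equation}
Note that $\ell = O(n)$. Choose $\nu \in \mathcal{V}$ within $1/M$ of the direction of the strip, choose $o \in \ell\Z^2$ with $|z - o| \le \ell$, and set $W(D,u) := (a, \ell, o, \nu)$.

The site $z$ shows that $D$ touches this window. To see that $D$ also fits it, observe that every $y$ in the set~\eqref{eq:thin} satisfies $|\< y - o, \nu^\perp \>| \le \ell + 2\ell + \ell$. Every side site is within $2M\ell$ of $z$ and has $|\< y - o, \nu^\perp \>| > 5\ell$, so no side site is in $S$.

Call a pair $(W,\K)$ \emph{$u$-active} if $W = W(D,u)$ and $\K$ is the $W$-class of $D$, for some $D$ in the support of $f$. For such a pair, use $f^2 \le 2\bar f^2 + 2(f - \bar f)^2$, where $\bar f$ is the mean of $f$ on $\K$. By Lemmas~\ref{lem:poincare} and~\ref{lem:ridge}, we obtain
$$\sum_{D \in \K \,:\, W(D,u) = W} f(D)^2 \le 2n^{-10} \sum_{D \in \K} f(D)^2 + C M^4 \ell^2 \, \E_\K(f).$$
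Now sum over the $u$-active pairs. At most $O(n^3 M \log n) \le n^5$ windows occur, and the classes of each window are disjoint. The first terms on the right therefore total at most half of the left-hand side, and so
\begin{equation}\label{eq:oneslope}
\sum_D f(D)^2 \le C M^4 \sum_{(W,\K) \ u\text{-active}} \ell^2 \, \E_\K(f)
\end{equation}
for every $u \in U$.

We must bound the total weight that an edge of $\D(G)$ receives in~\eqref{eq:oneslope}. Fix an edge $\{ D', D' \setminus \{x\} \}$ and a scale $\ell$. Let $U_\ell$ be the set of $u \in U$ for which the edge lies in the class of some $u$-active pair of scale $\ell$.

\begin{claim}\label{clm:slopes}
$U_\ell$ is contained in a union of discs of total area $O( M^6 / \ell^2 )$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:slopes}]
If $\ell < 2M^3$ then the disc $U$ suffices, so assume that $\ell \ge 2M^3$. Let $u \in U_\ell$, and let $W(D,u)$ be a window that witnesses this, with $z$, $\rho$ and $S$ as above. By the minimality of $\ell$, the set $S_0 := \{ y \in S : |y - z| \le M\ell \}$ lies in no strip of width $\ell/2$. The inradius of a planar convex set is at least a third of its width, so the convex hull of $S_0$ contains a disc of radius $\ell/6$.

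This disc contains a disc $\Delta$ of radius $\ell/12$ with centre in $(\ell/12)\Z^2$. Since $x$ is in the body $V$ of the window, $\Delta$ is within $O(M\ell)$ of $(x_1,x_2)$. Hence there are $O(M^2)$ possibilities for $\Delta$.

Recall that $D' \setminus V = D \setminus V$. It follows that $h_{D'} \le \rho$ everywhere, and that $h_{D'} \ge \rho - M - 1$ on $S_0$. The least concave majorant $\hat h$ of $h_{D'}$ therefore satisfies
$$\rho - M - 1 \le \hat h \le \rho \qquad \text{on } \Delta.$$
But $\hat h$ does not depend on $u$. If two slopes $u, u' \in U_\ell$ give the same disc $\Delta$, then their roofs differ by at most $M + 1$ on $\Delta$, and so $|u - u'| \le 12(M+1)/\ell$. Thus $U_\ell$ is covered by $O(M^2)$ discs of radius $O(M/\ell)$.
\end{proof}

For each $u$, the number of windows of scale $\ell$ whose body contains $x$ is $O(M^4)$: there are $M$ choices for $a$, $O(M^2)$ for $o$ and $O(M)$ for $\nu$. For each window, the edge lies in at most one class. Integrating~\eqref{eq:oneslope} over $U$ and applying the claim at each of the $O(\log n)$ scales, we conclude that
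$$\operatorname{area}(U) \sum_D f(D)^2 \le C M^{14} (\log n) \, \E_G(f).$$
Since $M = \lceil n^{\eps/20} \rceil$ and $n$ is large, this proves the proposition.
\end{proof}

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

It remains to turn Proposition~\ref{prop:willmore} into a bound on lifetimes. We cover the minus sites by a down-set whose motion is reversible, except for at most $|\partial Q|$ steps.

\begin{lemma}\label{lem:three}
Let $\alpha = 1/2$ and $0 < \eps < 1$, and let $n$ be sufficiently large. If\/ $\emptyset \ne Q \subset [n]^3$, then for every $t \ge 0$,
$$\P\big( \tau(Q) > t \big) \le n^{6|\partial Q|} \exp\big( - n^{-\eps} t / 4 \big).$$
\end{lemma}

\begin{proof}
Set $\Omega := \{ X^\downarrow : \emptyset \ne X \subset Q \}$, and note that the maximal elements of each $D \in \Omega$ lie in $Q$. A set $D \in \Omega$ is determined by the number of sites of $D \cap Q$ on each vertical line that meets $Q$. There are at most $|\partial Q|$ such lines, so
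\begin{equation}\label{eq:states}
|\Omega| \le (n+1)^{|\partial Q|}.
\end{equation}

Define a Markov chain $(D_t)$ on $\Omega \cup \{\emptyset\}$, with $D_0 = Q^\downarrow$, as follows. Suppose that the state is $D$ when the clock of a site $x \in Q$ rings.
\begin{itemize}
\item If the coin shows minus and $x$ is minimal in $\Z^3 \setminus D$, then move to $D \cup \{x\}$.
\item If the coin shows plus and $x$ is maximal in $D$, then move to $\big( (D \setminus \{x\}) \cap Q \big)^\downarrow$.
\end{itemize}

The minus sites of the dynamics in $Q$ always lie in $D_t$. Indeed, a site $x \notin D$ has three plus neighbours above it, so it becomes minus only if its three lower neighbours are minus and the coin shows minus. In that case $x$ is added to $D$. Similarly, a maximal site of $D$ has three plus neighbours, so it becomes plus whenever the coin shows plus. The other sites discarded in that move are outside $Q$. Hence $\P( \tau(Q) > t ) \le \P( D_t \in \Omega )$.

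Call the removal of $x$ from $D$ a \emph{collapse} if $D \setminus \{x\} \notin \Omega$. In this case $D \setminus \{x\}$ has a maximal element $y \notin Q$, which is discarded in the move. Since $y$ was not maximal in $D$, it is a neighbour of $x \in Q$. Sites outside $Q$ are never added, so every trajectory has at most $|\partial Q|$ collapses. Each of the remaining moves changes one site of $Q$, and has rate $1/2$, as does its reverse.

Write the generator of the chain on $\Omega$, killed at $\emptyset$, as $\mathcal{L} + J$. Here $\mathcal{L}$ is the generator of the chain killed at its first collapse, and $J$ is the matrix of rates of collapses between states of $\Omega$. Let $\| \cdot \|$ denote the operator norm on $\ell^2(\Omega)$. The state before a collapse is determined by $x$ and the state after it, so all row and column sums of $J$ are at most $n^3$. Thus $\|J\| \le n^3$.

\begin{claim}\label{clm:gap}
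$\| e^{t\mathcal{L}} \| \le e^{-\lambda t}$ for every $t \ge 0$, where $\lambda := n^{-\eps}/2$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:gap}]
The matrix $\mathcal{L}$ is symmetric and block diagonal, with blocks $\Omega_F := \{ D \in \Omega : D \setminus Q = F \}$. Given $f \colon \Omega_F \to \R$, set $G := Q \cup F$ and extend $f$ by zero to $\D(G)$.

Consider an edge $\{ D, D \setminus \{x\} \}$ of $\D(G)$. If $D \setminus \{x\} \in \Omega_F$, then $x \notin F$, so $x \in Q$ and $D \in \Omega_F$. If $D \in \Omega_F$, then $x \in Q$, and either $D \setminus \{x\} \in \Omega_F$ or the removal of $x$ is a collapse. So the edges that meet $\Omega_F$ correspond exactly to the reversible moves and the collapses, and therefore $\< f, -\mathcal{L} f \> = \E_G(f)/2$. The claim now follows from Proposition~\ref{prop:willmore}.
\end{proof}

Expanding according to the number and times of the collapses, we obtain
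$$\big\| e^{t(\mathcal{L} + J)} \big\| \le e^{-\lambda t} \sum_{k = 0}^{|\partial Q|} \frac{(n^3 t)^k}{k!} \le \bigg( \frac{2n^3}{\lambda} \bigg)^{|\partial Q|} e^{-\lambda t/2}.$$
By the Cauchy--Schwarz inequality, $\P( D_t \in \Omega ) \le |\Omega|^{1/2} \| e^{t(\mathcal{L} + J)} \|$. Together with~\eqref{eq:states}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:life}]
By Lemma~\ref{lem:size}$(b)$, each $3$-slice $Q_i$ of $Q$ lies in a translate of $[n]^3$. Apply Lemma~\ref{lem:three} with $\eps/2$ in place of $\eps$. Since $n^{-\eps} \le n^{-\eps/2}/8$ for large $n$, integrating the tail gives
$$\Ex\big[ \exp\big( n^{-\eps} \tau(Q_i) \big) \big] \le 1 + n^{6|\partial Q_i|} \le n^{7|\partial Q_i|}.$$
By Lemma~\ref{lem:slice}, it follows that $\Ex[ \exp( n^{-\eps} \tau(Q) ) ] \le n^{7n}$. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
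The lower bound was noted in the introduction. For the upper bound, let $0 < \eps < 1/2$ and set $n := \lceil t^{1 - 2\eps} \rceil$. By Proposition~\ref{prop:reduce} and Theorem~\ref{thm:life},
$$\theta(t) \le e^{-n} + \exp\big( C n \log n - (2dn)^{-\eps} t \big) \le 2e^{-n}$$
for all large $t$, since $(2dn)^{-\eps} t \ge t^{1-\eps}$ and $n \log n = o(t^{1-\eps})$. As $\eps$ was arbitrary, and $p_0$ does not depend on $\eps$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $\eta > 0$ be a sufficiently small constant. For~$(a)$, apply Proposition~\ref{prop:reduce} and Lemma~\ref{lem:planar}$(a)$ with $n := \lceil \eta \sqrt{t} \, \rceil$. For~$(b)$, use Lemma~\ref{lem:planar}$(b)$ instead, with $n := \lceil \eta t \rceil$. In both cases we obtain $\theta(t) \le 2e^{-n}$ for all large $t$, as required.
\end{proof}

\end{document}
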